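# Signatures and the locally flat slice genus of torus links

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an oriented link $L\subset S^3=\partial D^4$, let $\chi_s(L)$ and $\chi_T(L)$ be the largest Euler characteristics of smooth and of locally flat surfaces in $D^4$ bounded by $L$. Kronheimer–Mrowka and Rudolph computed $\chi_s$ for links cut out by complex curves. I compute $\chi_T$ for every torus link. In particular, the topological slice genus of a torus knot is half its maximal Levine–Tristram signature, and is asymptotically half its smooth slice genus. The tool is a local–global principle for Seifert pairings. It also determines, for every link of a plane curve singularity, the best locally flat surface whose complement has infinite cyclic group. As an application, I answer Rudolph's question on locally flat surfaces of geometric degree $d$ in $\mathbb{CP}^2$.

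## 1. A short history of the two slice genera

Links in this note are smooth and oriented. Surfaces are compact and oriented, and those in $D^4$ have no closed components. Following Rudolph [18], write $\chi_s(L)$ for the largest Euler characteristic of a smooth surface in $D^4$ with boundary $L$. Allowing topologically locally flat embeddings (*$T$-embeddings*) gives a second number, $\chi_T(L)$. Admitting only connected $T$-embedded surfaces whose complement has infinite cyclic fundamental group gives a third, $\chi_{\mathbb Z}(L)\le\chi_T(L)$. The two slice genera of a knot are $g_s=(1-\chi_s)/2$ and $g_T=(1-\chi_T)/2$.

Kronheimer and Mrowka [10] proved that $\chi_s$ of the link of a singularity is the Euler characteristic of its Milnor fiber. For the torus link $O\{p,q\}$ this is $1-(p-1)(q-1)$. From the case $O\{d,d\}$, Rudolph [18] deduced the same statement for any nonsingular piece of complex plane curve in $D^4$. He also deduced the slice-Bennequin inequality $\chi_s(\widehat\beta)\le m-e(\beta)$ for $m$-string braids of exponent sum $e(\beta)$, with equality for quasipositive braids.

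These formulas fail for $\chi_T$, as Rudolph had already found using Freedman's work [17]. In [18] he obtained from $O\{5,5\}$ a $T$-embedded surface in $\mathbb{CP}^2$ of degree $5$ and genus $5$ that meets a line only five times. He asked whether the minimal surfaces of Lee and Wilczyński [11] can meet a line only $d$ times in every degree $d$.

The true value of $\chi_T$ has remained unknown even for torus knots. Signatures show that the limit of $g_T/g_s$ for large torus knots is at least $1/2$. Baader, Feller, Lewark, and Liechti [2] showed that it is less than $3/4$, and McCoy [16] that it is at most $2/3$. Baader, Banfield, and Lewark [1] lowered this to $14/27$. They also proved that the signature bound on $g_T$ is exact for three strands and off by at most one for four and six strands, and they proposed that it is exact for all torus knots. The corresponding statement for positive braid knots is false, by a recent result of Yanagida [22].

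In §4 I prove that, for all $p,q\ge2$,
$$\chi_T(O\{p,q\})=1-(p-1)(q-1)+2\kappa(p,q),$$
where
$$\kappa(p,q)=\min_{0\le\theta\le1}\#\Big\{(i,j):\ 0<i<p,\ \ 0<j<q,\ \ \frac ip+\frac jq\notin[\theta,\theta+1]\Big\}.$$
This establishes the equality proposed in [1] and shows that the limit is $1/2$. I also compute $\chi_{\mathbb Z}$ for every link of a singularity, and $\chi_T$ for those whose Alexander polynomial has no repeated root. The surfaces come from the Realization Theorem of §3, which applies to arbitrary links. Section 2 contains preliminaries on Seifert pairings. Section 5 answers Rudolph's question.

*Remarks.* (1) As in [17, 2], the genus is lowered by finding a piece of a Seifert surface whose boundary has Alexander polynomial $1$. What is new is that the piece is found over $\mathbb R$ and then made integral by the arithmetic of quadrics.

(2) For links of singularities that are not torus links and whose Alexander polynomials have repeated roots, I determine $\chi_T$ only up to an error bounded by the largest multiplicity of a root. I do not know whether $\chi_T=\chi_{\mathbb Z}$ for all of them.

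## 2. Seifert pairings

### Two numerical invariants

**Definitions.** Let $V$ be a bilinear form on a lattice of rank $n$. Put
$$S=V+V^{\top},\qquad A=V-V^{\top},\qquad H_\xi=\xi V+\bar\xi V^{\top}\quad(|\xi|=1).$$
Let $\kappa(V)$ be the minimum, over $\xi$, of the number of positive eigenvalues of the hermitian form $H_\xi$. (This makes sense for real forms too.) Let $\rho(V)$ be the least rank of $aV+bV^{\top}$, where $(a,b)\neq(0,0)$ ranges over pairs of elements of all fields.

Since $H_{-\xi}=-H_\xi$, every $H_\xi$ also has at least $\kappa$ negative eigenvalues, and $\kappa(-V)=\kappa(V)$.

Now let $V$ be the Seifert pairing of a connected Seifert surface $\Sigma$ for $L$, so that $\chi(\Sigma)=1-n$ and $\Delta_L(t)=\det(tV-V^\top)$. For $\xi\ne\pm\sqrt{-1}$, the form $H_\xi$ is a nonzero real multiple of the Levine–Tristram form at $\omega=-\xi^2$. I write $\sigma(\omega)$ and $\eta(\omega)$ for the signature and nullity of the latter.

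**Lemma 1.** *If $\Sigma$ is a fiber surface and $L$ is a closed $m$-string braid, then $\rho(V)\ge n-m+1$.*

*Proof.* Since $V$ is unimodular, only the matrices $tV-V^\top$ with $t\neq0$ need be considered. They are specializations of a presentation matrix for $H_1$ of the infinite cyclic cover. The homology of that cover relative to the preimage of a base point is $H_1\oplus\mathbb Z[t^{\pm1}]$. It has $m$ generators, because the link group does. So each specialization has corank at most $m-1$. ∎

### Obstructions

**Lemma 2.** *Let $F\subset D^4$ be a connected $T$-embedded surface bounded by $L$, and write $\chi(F)=\chi(\Sigma)+2k$.*

(a) *$V$ vanishes on a subspace of $H_1(\Sigma;\mathbb Q)$ of dimension at least $k$.*

(b) *$S$ has at least $k$ eigenvalues of each sign.*

(c) *If $\pi_1(D^4\setminus F)\cong\mathbb Z$, then $k\le\kappa(V)$.*

*Proof.* Note that $k=g(\Sigma)-g(F)$.

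(a) This is Taylor's argument [20]; see [12, 7] for the locally flat setting. Extend over the exterior $X$ of $F$ a circle-valued map having $\Sigma$ as a regular level. Topological transversality [8, Chapter 9] then gives a compact oriented bicollared $3$-manifold $R\subset D^4$ bounded by $\Sigma\cup F$. The pairing $V$ vanishes on the classes of $H_1(\Sigma;\mathbb Q)$ that die in $R$.

If $L$ has $r$ components, $\Sigma\cup F$ has genus $h=g(\Sigma)+g(F)+r-1$. In the $2h$-dimensional space $H_1(\Sigma\cup F;\mathbb Q)$, the classes that die in $R$ form a subspace of dimension $h$, and $H_1(\Sigma;\mathbb Q)$ is a subspace of dimension $2g(\Sigma)+r-1$. These subspaces meet in dimension at least $k$.

(b) The Levine–Tristram form at $\omega$ has at least $k$ eigenvalues of each sign if and only if
$$|\sigma(\omega)|+\eta(\omega)\le b_1(F).\tag{1}$$
For $\omega=-1$, (1) is the Murasugi–Tristram inequality for connected locally flat surfaces [4, Theorem 2.12].

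(c) Let $\omega\ne1$, and use the coefficients $\mathbb C_\omega$ on which a meridian acts by $\omega$. Since $\pi_1(X)\cong\mathbb Z$, the groups $H_0(X)$, $H_1(X)$, and $H_1(X,\partial X)$ vanish. By duality, $H_2(X)$ is the only homology, so it has dimension $\chi(X)=b_1(F)$. Its intersection form has signature $\sigma(\omega)$ [5] and nullity $\dim H_1(\partial X)=\eta(\omega)$. Thus (1) holds for all $\omega\ne1$. The remaining forms $\pm\sqrt{-1}A$ have $g(\Sigma)\ge k$ positive eigenvalues. ∎

### Real pairings

Call a real subspace *Euclidean* if the restriction of $V$ to it is symmetric and positive definite. The next lemma is a real relative of the Li–Sze theorem on higher rank numerical ranges [13]. Compare also Borodzik and Friedl's treatment of real Blanchfield pairings [3].

**Lemma 3.** *A real bilinear form with $\kappa(V)\ge k$ has a Euclidean subspace of dimension $k$.*

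*Proof.* We may assume that $n$ is even. Indeed, $\kappa(V\oplus(-1))\ge\kappa(V)$, and a Euclidean subspace for $V\oplus(-1)$ projects isomorphically onto one for $V$.

We may also assume that $V$ is generic. The hypothesis is open, so it holds for all forms near $V-\varepsilon I$ when $\varepsilon>0$ is small. Granting the lemma for generic forms, a limit in the Grassmannian gives a $k$-dimensional subspace on which $V-\varepsilon I$ is symmetric and positive semidefinite. This subspace is Euclidean for $V$.

So let $S$ and $A$ be nondegenerate, and let the operator $J$ defined by $S(x,y)=A(Jx,y)$ have simple eigenvalues. Eigenvectors for $\lambda$ and $\lambda'$ are orthogonal for both forms unless $\lambda+\lambda'=0$. Hence $\mathbb R^n$ splits, orthogonally for both forms, into $E\oplus E'$ and some planes. Here $E$ and $E'$ belong to the eigenvalues with positive and with negative real part, and each plane belongs to a pair of imaginary eigenvalues.

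Both forms vanish on $E$ and on $E'$, and $A$ pairs these spaces dually. Put $b=\dim E$. By Lyapunov's theorem, $E$ has an inner product with $\langle Jx,x\rangle>0$ for $x\neq0$. Define $B:E\to E'$ by $A(x,By)=\langle x,y\rangle$. On the graph of $B$, the form $A$ vanishes and $S(x+Bx,x+Bx)=2\langle Jx,x\rangle$. So the graph is Euclidean of dimension $b$.

Each plane has coordinates in which
$$S=\pm(x_1y_1+x_2y_2),\qquad A=t^{-1}(x_1y_2-x_2y_1),\qquad t>0,$$
and the numbers $t$ are distinct. Let $t_1>\dots>t_u$ belong to the positive planes and $t'_1<\dots<t'_v$ to the negative ones. For $s\ge0$, the form $S+\sqrt{-1}\,sA$ has at most $b+u+c(s)$ positive eigenvalues, where
$$c(s)=\#\{i:t_i>s\}+\#\{j:t'_j<s\}.$$
Thus $k\le b+u+h$, where $h=\min_s c(s)\le\min\{u,v\}$. For $1\le i\le h$ we have $t'_{h+1-i}<t_i$, since otherwise any $s$ between these two numbers would give $c(s)\le h-1$.

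Pair the corresponding planes. For a pair with parameters $t'<t$, consider the map $(x_1,x_2)\mapsto\sqrt{t'/t}\,(x_1,-x_2)$ from the positive plane to the negative one. Its graph is a Euclidean plane. Each of the $u-h$ unpaired positive planes contains a Euclidean line. The sum of all these subspaces is Euclidean, of dimension $b+2h+(u-h)\ge k$. ∎

### Integral pairings

Let $V$ be defined on a lattice $M$ of rank $n$. Put $Q(w)=V(w,w)$, a quadratic form with polar form $S$. Over any field, call a vector $w$ *free* if the linear forms $V(w,\cdot)$ and $V(\cdot,w)$ are independent. The vectors that are not free make up the union of the kernels of the forms $aV+bV^\top$, $(a,b)\ne(0,0)$. A free zero of $Q$ is *nonsingular*, that is, $S(w,\cdot)\ne0$.

**Lemma 4.** *Suppose $\rho(V)\ge4$. Let $\Omega$ be a nonempty open subset of the set of nonsingular real zeros of $Q$, invariant under nonzero scalars. Then $\Omega$ contains a vector $w\in M$ for which the map $x\mapsto(V(w,x),V(x,w))$ takes $M$ onto $\mathbb Z^2$.*

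*Proof.* For a prime $\ell$, call a nonzero vector of $M\otimes\mathbb Q_\ell$ *$\ell$-free* if a primitive multiple of it is free modulo $\ell$. This is an open condition. It suffices to find a rational vector in $\Omega$ that is $\ell$-free for every $\ell$.

*Step 1: $Q$ has an $\ell$-free zero for every $\ell$.* Let $\psi$ be a nontrivial additive character of $\mathbb F_\ell$. Since $S$ has rank at least $4$ modulo $\ell$, squaring the Gauss sum gives $|\sum_x\psi(cQ(x))|\le\ell^{n-2}$ for $c\neq0$. Hence $Q$ has at least $\ell^{n-1}-(\ell-1)\ell^{n-3}$ zeros modulo $\ell$. At most $(\ell+1)\ell^{n-4}$ vectors are not free. The difference is $\ell^{n-4}(\ell^3-\ell^2-1)>0$, so there is a free zero modulo $\ell$. It lifts by Hensel's lemma.

*Step 2: a parametrization.* By the Hasse–Minkowski theorem, applied modulo the radical, $Q$ has a nonsingular rational zero. The cone $Q=0$ is absolutely irreducible, so its rational points are Zariski dense in it. The complex vectors that are not free form a closed cone $Z$ of dimension at most $n-3$. So $Q$ has a zero $f\in M$ outside $Z$. Put
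$$\varphi(x)=S(f,x)\,x-Q(x)\,f.$$
Then $Q(\varphi(x))=0$ for all $x$, and $\varphi(w)=S(f,w)w$ if $Q(w)=0$.

Let $U_\infty$ be the set of real $x$ with $\varphi(x)\in\Omega$. Let $U_\ell$ be the set of $\ell$-adic $x$ with $\varphi(x)$ nonzero and $\ell$-free. These sets are open and invariant under nonzero scalars. They are nonempty, because no nonempty open set of nonsingular zeros lies in the hyperplane $S(f,\cdot)=0$.

The closed complex cone $Y=\varphi^{-1}(Z)$ has dimension at most $n-2$. Indeed, if $x\in Y$ and $S(f,x)\ne0$, then $x\in Z+\mathbb Cf$. If $x\in Y$ and $S(f,x)=0$, then $Q(x)=0$ because $f\notin Z$, and these two equations define a set of codimension $2$.

*Step 3: restriction to a line.* This is the usual device for strong approximation off a set of codimension $2$. Choose $v\in M\cap U_\infty$ outside $Y$. Then $\varphi(v)$ is free modulo all primes outside a finite set $\Pi$. By weak approximation, choose $u\in M$ that lies in $U_\ell$ for each $\ell\in\Pi$ and outside the Zariski closure of $Y+\mathbb Cv$.

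No vector $su+tv$ with $(s,t)\ne(0,0)$ lies in $Y$. So the $2\times2$ minors that test the freeness of $\varphi(su+tv)$ are integral binary forms with no common zero in $\mathbb P^1(\mathbb C)$. They therefore have no common zero in $\mathbb P^1(\mathbb F_\ell)$ for $\ell$ outside a finite set $\Pi'\supset\Pi$. By weak approximation on $\mathbb P^1$, choose coprime integers $s,t$ such that $(s:t)$ is

- close to $(0:1)$ over $\mathbb R$,
- close to $(1:0)$ over $\mathbb Q_\ell$ for $\ell\in\Pi$,
- congruent to $(0:1)$ modulo $\ell$ for $\ell\in\Pi'\setminus\Pi$.

Then $\varphi(su+tv)$ lies in $\Omega$ and is $\ell$-free for every $\ell$. ∎

## 3. Realization Theorem; positive braids

Freedman's disk theorem enters through the following result of Feller and Lewark, which refines [2, Proposition 3].

**Theorem** [7, Theorem 1]. *Let $\Sigma$ be a connected Seifert surface for $L$. Suppose that the Seifert pairing, restricted to some subgroup of rank $2k$, has a matrix $B$ with $\det(tB-B^\top)=t^k$. Then $\chi_{\mathbb Z}(L)\ge\chi(\Sigma)+2k$.*

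**Realization Theorem.** *Let $\Sigma$ be a connected Seifert surface for a link $L$, and let $\kappa$ and $\rho$ be the invariants of its Seifert pairing. Then*
$$\chi(\Sigma)+2\min\{\kappa,\lfloor\rho/4\rfloor\}\ \le\ \chi_{\mathbb Z}(L)\ \le\ \chi(\Sigma)+2\kappa .$$
*In particular, $\chi_{\mathbb Z}(L)=\chi(\Sigma)+2\kappa$ whenever $4\kappa\le\rho$.*

*Proof.* The right inequality is Lemma 2(c). For the left one, I prove the following statement by induction on $k$.

$(*)$ *Let $V$ be a form on a lattice $M$. Suppose that $\rho(V)\ge4k$, that $S$ has at least $2k$ negative eigenvalues, and that $M\otimes\mathbb R$ has a Euclidean subspace $P$ of dimension $k$. Then there are $w_1,\dots,w_k\in M$ such that $V(w_i,w_j)=0$ for all $i,j$, and the $2k$ linear forms $V(w_i,\cdot)$, $V(\cdot,w_i)$ map $M$ onto $\mathbb Z^{2k}$.*

The case $k=0$ is vacuous, so let $k\ge1$. Call a real subspace $U$ *Lorentzian* if it has dimension $k+1$, $A$ vanishes on it, and $S$ has signature $(k,1)$ on it. Let $\Omega$ be the set of real zeros of $Q$ that lie outside $\ker A$ and in some Lorentzian subspace. Such zeros are nonsingular.

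The set $\Omega$ is nonempty. The $A$-orthogonal complement of $P$ has codimension at most $k$, so it contains vectors $z$ with $Q(z)<0$. It is not contained in $\ker A$, which has codimension at least $4k$, so we may take $z\notin\ker A$. Then $P+\mathbb Rz$ is Lorentzian. It is spanned by zeros of $Q$, so one of these lies outside $\ker A$.

The set $\Omega$ is open among the zeros of $Q$. The Lie group of linear automorphisms of $A$ acts transitively on the complement of $\ker A$, so its orbit maps there are open. Thus any vector near $w\in\Omega$ is $gw$ for an automorphism $g$ near the identity. If $U\ni w$ is Lorentzian, then so is $gU$.

Take $w_1\in\Omega\cap M$ as in Lemma 4, lying in a Lorentzian subspace $U$, and put
$$M_1=\{x\in M:\ V(w_1,x)=V(x,w_1)=0\}.$$
This is a direct summand of corank $2$. Restriction to $M_1$ therefore lowers $\rho$ by at most $4$, and lowers the negative index of $S$ by at most $2$. The $S$-orthogonal complement of $w_1$ in $U$ lies in $M_1\otimes\mathbb R$ and contains a Euclidean subspace of dimension $k-1$. So the induction hypothesis gives $w_2,\dots,w_k\in M_1$. The first two linear forms map $M$ onto $\mathbb Z^2$, and the others map their kernel $M_1$ onto $\mathbb Z^{2k-2}$. This proves $(*)$.

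Now let $V$ be the Seifert pairing and $k=\min\{\kappa,\lfloor\rho/4\rfloor\}$. Since $S$ has rank at least $4k$, one of $\pm S$ has at least $2k$ negative eigenvalues. By Lemma 3, $(*)$ applies to the corresponding form $\pm V$, and its conclusion does not depend on the sign. Choose $y_1,\dots,y_k$ with $V(w_i,y_j)=\delta_{ij}$ and $V(y_j,w_i)=0$. On the vectors $w_1,\dots,w_k,y_1,\dots,y_k$, the pairing has a matrix
$$B=\begin{pmatrix}0&I\\0&C\end{pmatrix},\qquad\det(tB-B^\top)=t^k .$$
In particular these vectors are independent, and the Feller–Lewark theorem applies. ∎

This measures how badly the slice-Bennequin inequality fails for locally flat surfaces.

**Corollary.** *Let $\beta$ be a positive $m$-string braid in which every generator occurs, and let $\kappa$ be computed from the fiber surface of $\widehat\beta$. Then*
$$\chi_T(\widehat\beta)\ \ge\ m-e(\beta)+2\min\Big\{\kappa,\ \Big\lfloor\frac{e(\beta)-2m+2}{4}\Big\rfloor\Big\}.$$

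*Proof.* Here $n=e(\beta)-m+1$. Apply Lemma 1 and the Realization Theorem. ∎

## 4. Links of singularities; torus links

For the link of an isolated plane curve singularity, take $\Sigma$ to be the fiber surface. Then $n$ is the Milnor number $\mu$, and $\chi_s=1-\mu$ by [10]. Any two components of the link have positive linking number, so *every $T$-embedded surface that it bounds in $D^4$ is connected.*

The next lemma is a variant of Tomari's inequality $8p_g<\mu$ for double points [21].

**Lemma 5.** *For a singularity of multiplicity $d\ge2$, we have $4\kappa\le\mu-d+1\le\rho$.*

*Proof.* The link is a closed $d$-string braid, so the second inequality is Lemma 1.

For a reduced curve germ $\Gamma=\{f=0\}$, let $p_g(\Gamma)$ be the geometric genus of the surface germ $u^2=f$. Put $D(\Gamma)=\mu(\Gamma)-1-8p_g(\Gamma)$, so that $D=-1$ for a smooth germ.

Let $\Gamma$ have multiplicity $d\ge2$, and blow up the origin. The strict transform $\widetilde\Gamma$ meets the exceptional curve $E$ in points $x_1,\dots,x_s$, where $1\le s\le d$. Put $\Gamma'=\widetilde\Gamma$ if $d$ is even, and $\Gamma'=\widetilde\Gamma\cup E$ if $d$ is odd. Repeating this step at singular points (the canonical resolution) ends with a smooth curve, and Horikawa's formula [9] reads
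$$p_g(\Gamma)=\binom{\lfloor d/2\rfloor}{2}+\sum_i p_g(\Gamma',x_i).$$
Milnor's formula $\mu=2\delta-r+1$, for a germ with $r$ branches, gives
$$\mu(\Gamma)-1=d(d-1)+\sum_i\big(\mu(\widetilde\Gamma,x_i)-1\big).$$
It also shows that adjoining $E$ to $\widetilde\Gamma$ increases the last sum by $2d-s$. Therefore
$$D(\Gamma)=\sum_iD(\Gamma',x_i)+\begin{cases}d,& d\text{ even},\\ d-3+s,& d\text{ odd}.\end{cases}$$
If $d$ is odd, $\Gamma'$ is singular at each $x_i$. Induction on the length of the canonical resolution now shows that $D\ge0$ for singular germs. More precisely, $D(\Gamma)\ge d-s$ for even $d$, and $D(\Gamma)\ge d-2$ for odd $d$.

The intersection form on the Milnor fiber of $u^2=f$ is $\pm S$. Let $\mu_+$ and $\mu_0$ be its positive index and its nullity, so that $\kappa\le\mu_+$. By Durfee [6], $\mu_++\mu_0=2p_g$, and $\mu_0$ is the first Betti number of the exceptional set of a resolution. Hence
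$$\mu-4\kappa\ge D(\Gamma)+1+4\mu_0 .$$
This finishes the odd case.

For even $d$, it remains to see that $\mu_0\ge s-2$. In the double cover of the blow-up branched along $\widetilde\Gamma$, the preimage $C$ of $E$ is a connected compact curve with $\chi(C)=4-s$. So $b_1(C)\ge s-2$. Resolve this normal double cover. The resulting exceptional set over the origin maps onto $C$ with connected fibers, so $\mu_0\ge b_1(C)$. ∎

**Singularity Theorem.** *If $L$ is the link of an isolated plane curve singularity, then*
$$\chi_{\mathbb Z}(L)=\chi_s(L)+2\kappa .$$
*If the roots of $\Delta_L$ have multiplicity at most $m$, then $0\le\chi_T(L)-\chi_{\mathbb Z}(L)\le2\lfloor m/2\rfloor$. In particular, $\chi_T(L)=\chi_s(L)+2\kappa$ if the roots are simple.*

*Proof.* The first assertion follows from Lemma 5 and the Realization Theorem.

Let $H_{\xi_0}$ have exactly $\kappa$ positive eigenvalues. By Rellich's theorem, the eigenvalues of $H_\xi$ are analytic functions of $\arg\xi$. Their product is $\pm\bar\xi^{\,n}\Delta_L(-\xi^2)$, so their orders of vanishing at $\xi_0$ add up to at most $m$. An eigenvalue that vanishes at $\xi_0$ and is positive on both sides vanishes to order at least $2$. Thus, on one side of $\xi_0$, the form $H_\xi$ is nondegenerate and has at most $\kappa+\lfloor m/2\rfloor$ positive eigenvalues. This number bounds the dimension of any subspace on which $V$ vanishes. Now apply Lemma 2(a). ∎

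### Torus links

Fix $2\le p\le q$. Up to a sign, which does not matter here, the Seifert pairing of $O\{p,q\}$ is $V=-V_p\otimes V_q$ [19]. Here $V_p$ is the square matrix of size $p-1$ with $1$ on the diagonal, $-1$ just above it, and $0$ elsewhere.

Identify $\mathbb C^{p-1}$ with the polynomials of degree at most $p-2$. Then
$$V_p(f,\bar g)=\frac1p\sum_{\zeta^p=1,\ \zeta\ne1}(1-\zeta)\,f(\zeta)\,\overline{g(\zeta)}.$$
So the sesquilinear form $V(x,\bar y)$ is diagonal in a basis indexed by the pairs $(i,j)$ with $0<i<p$ and $0<j<q$. The diagonal entries are positive multiples of
$$\exp(\pi\sqrt{-1}\,\alpha),\qquad\alpha=\alpha(i,j)=\frac ip+\frac jq .$$

For $0\le\theta\le1$, put $\xi(\theta)=\sqrt{-1}\exp(-\pi\sqrt{-1}\,\theta)$. The diagonal entries of $H_{\xi(\theta)}$ have the signs of $-\sin\pi(\alpha-\theta)$. The numbers of positive and of negative entries are therefore (compare [14])
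$$a(\theta)=\#\{(i,j):\alpha\notin[\theta,\theta+1]\},\qquad b(\theta)=\#\{(i,j):\alpha\in(\theta,\theta+1)\}.$$
The symmetry $\alpha\mapsto2-\alpha$ gives $b(\theta)=b(1-\theta)$ and
$$a(\theta)=N(\theta)+N(1-\theta),\qquad\text{where } N(\theta)=\#\{(i,j):\alpha<\theta\}.$$
By definition, $\kappa(p,q)=\min a$.

**Lemma 6.** *We have $\kappa(V)=\kappa(p,q)$. The minimum of $a$ is attained at a rational $\theta$ with $|\theta-\frac12|\le\frac1{2p}$.*

*Proof.* The points $\pm\xi(\theta)$ cover the circle, so $\kappa(V)$ is the smaller of $\min a$ and $\min b$. Let $\mathcal T$ be the set of pairs with $\alpha<\frac12$. Its translates by $(\lfloor p/2\rfloor,0)$ and $(0,\lfloor q/2\rfloor)$ are disjoint, and they consist of pairs with $\frac12<\alpha<1$. So $b(\theta)\ge2|\mathcal T|=a(\frac12)$ for $\theta\le\frac12$, and by symmetry for all $\theta$. This proves the first assertion.

The step function $a$ attains its minimum at some rational $\theta\le\frac12$. If $\theta<\frac12-\frac1{2p}$, then $\theta<1-\theta-\frac1q$, and shifting the index $j$ gives
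$$a\big(\theta+\tfrac1q\big)-a(\theta)=\#\big\{i\ge1:\tfrac ip<\theta\big\}-\#\big\{i\ge1:\tfrac ip<1-\theta-\tfrac1q\big\}\le0 .$$
So $\theta$ may be increased in steps of $1/q$ until it enters the stated interval, whose length is at least $1/q$. ∎

**Torus Link Theorem.** *For all $p,q\ge2$,*
$$\chi_T(O\{p,q\})=\chi_{\mathbb Z}(O\{p,q\})=1-(p-1)(q-1)+2\kappa(p,q).$$

*Proof.* Assume $p\le q$. The second equality follows from the Singularity Theorem and Lemma 6. For the first, let $F$ be any $T$-embedded surface bounded by $O\{p,q\}$. It is connected; write $\chi(F)=\chi(\Sigma)+2k$. With $\theta$ as in Lemma 6, we must show that $k\le a(\theta)$.

If $\theta=\frac12$, this is Lemma 2(b). Otherwise let $m$ be the denominator of $\theta$. Then $\frac1{2m}\le|\theta-\frac12|\le\frac1{2p}$, so $m\ge p$. I now pass to a Galois conjugate, as Livingston does in [15].

By Lemma 2(a), $V$ vanishes on a complex subspace $W$ of dimension at least $k$ that is defined over $\mathbb Q$. The radical of $H_{\xi(\theta)}$ is
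$$R_\omega=\{x:\ V(x,\cdot)=\omega V(\cdot,x)\},\qquad\omega=\exp(2\pi\sqrt{-1}\,\theta).$$
It is spanned by the basis vectors with $\alpha\equiv\theta\pmod1$.

Put $\omega'=\exp(2\pi\sqrt{-1}/m)$. Every $\alpha$ exceeds $1/p\ge1/m$, so $R_{\omega'}$ is spanned by basis vectors with the single value $\alpha=1+1/m$. Hence $V(x,\bar x)\ne0$ for all nonzero $x\in R_{\omega'}$, and so $W\cap R_{\omega'}=0$. This is a statement about linear equations over $\mathbb Q(\omega')$. Since $\omega$ is a Galois conjugate of $\omega'$, it follows that $W\cap R_\omega=0$.

Thus $W$ embeds as an isotropic subspace in the nondegenerate quotient of $H_{\xi(\theta)}$. Therefore $k\le\dim W\le a(\theta)$. ∎

**Corollary.** *For a torus knot $K=O\{p,q\}$,*
$$g_T(K)=\tfrac12\max\{|\sigma(\omega)|:\ |\omega|=1,\ \Delta_K(\omega)\ne0\},$$
*and*
$$\frac{(p-1)(q-1)}4\ \le\ g_T(K)\ \le\ \frac{pq}4+\frac{p+q+1}2 .$$
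*In particular, $g_T/g_s\to\frac12$ as $\min\{p,q\}\to\infty$.*

*Proof.* We have $2g_T=n-2\kappa$. The roots of $\Delta_K$ are simple, so, as in the proof of the Singularity Theorem, $\kappa$ is attained at a nondegenerate $H_\xi$. This gives the signature formula. The lower bound is Lemma 5.

For the upper bound, put $\varepsilon=\frac1p+\frac1q$. The unit squares whose upper right corners are counted by $N(\theta)$ cover the triangle $x,y>0$, $\frac xp+\frac yq<\theta-\varepsilon$. So $N(\theta)\ge\frac{pq}2\max\{\theta-\varepsilon,0\}^2$. By convexity,
$$a(\theta)\ge pq\,\max\{\tfrac12-\varepsilon,0\}^2\ge\tfrac{pq}4-p-q .$$
Substitute this in $g_T=\frac12(p-1)(q-1)-\kappa(p,q)$. ∎

## 5. Surfaces of geometric degree $d$ in $\mathbb{CP}^2$

The *geometric degree* of a closed connected $T$-embedded surface in $\mathbb{CP}^2$ is the least number of points in which an isotopic surface meets a line transversally [18]. As usual, transversality means that the surface meets some tubular neighborhood of the line in fibers. The geometric degree is at least the algebraic (homological) degree.

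Lee and Wilczyński [11] showed that, among surfaces of algebraic degree $d\ge2$ whose complement has cyclic fundamental group, the least genus is $\lfloor d^2/4\rfloor-1$. Rudolph asked whether their surfaces can be chosen with geometric degree $d$, having shown this for $d=5$. They can.

**Proposition.** *For every $d\ge2$, the least genus of a $T$-embedded surface in $\mathbb{CP}^2$ of algebraic and geometric degree $d$ is $\lfloor d^2/4\rfloor-1$. It is attained by a surface whose complement has cyclic fundamental group.*

*Proof.* The complement of an open tubular neighborhood of a line is a $4$-ball, and $d$ positively oriented fibers meet its boundary in $O\{d,d\}$. So the surfaces in question are, up to isotopy, exactly those obtained by capping off with $d$ disks a $T$-embedded surface $F\subset D^4$ bounded by $O\{d,d\}$. By the Torus Link Theorem, their least genus is $\binom{d-1}2-\kappa(d,d)$. It is attained with $\pi_1(D^4\setminus F)\cong\mathbb Z$, and this group maps onto the group of the complement in $\mathbb{CP}^2$.

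For $p=q=d$, the function $a$ is lower semicontinuous and is constant between consecutive multiples of $1/d$. With Lemma 6, this shows that its minimum is attained at some $\theta=c/d$ with $0<c<d$. There
$$\binom{d-1}2-a(c/d)=\binom{d-1}2-\binom{c-1}2-\binom{d-c-1}2=c(d-c)-1 .$$
The maximum of this expression is $\lfloor d^2/4\rfloor-1$. ∎

*Remark.* The lower bound assumes nothing about the fundamental group or about the prime factors of $d$. For $d=5$ the Proposition gives genus $5$, recovering the example in [18].
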